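\documentclass[10pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{pro}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{cl}[theo]{Claim}
\newtheorem{conj}[theo]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{algo}{Algorithm}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\opt}{\textsc{opt}}
\newcommand{\cost}{\textsc{cost}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nm}[1]{\lVert #1\rVert}
\title{\bf The Round Complexity of Parallel $k$-Center Clustering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $k$-center in arbitrary metric spaces on the low-local-space Massively Parallel Computation (MPC) model, in which a machine holds $\Oh(n^\delta)$ words for a constant $\delta\in(0,1)$. For large $k$, the algorithms of Bateni et al.\ (2021), Coy, Czumaj and Mishra (2023) and Czumaj et al.\ (2025) rely on Euclidean geometry. We show that without geometry a constant approximation takes $\Theta(\log\log\log n)$ rounds. The upper bound is unconditional and uses at most $k$ centers. The lower bound assumes the 1-vs-2 cycles conjecture, applies to all algorithms, and holds even if $k\cdot 2^{\sqrt{\log n}}$ centers may be opened. We also nearly determine the best ratio attainable in a constant number of rounds: $\Oh(\log\log n)$ is possible and, under the conjecture, $o(\log\log n/\log\log\log n)$ is not. The hard metrics come from a quasimorphism on a free product of two cyclic groups.
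\end{abstract}

\section{Introduction}

Clustering is a basic way of summarizing a large data set. In the \emph{$k$-center} problem we are given $n$ points of a metric space, and we must pick $k$ of them as centers so as to minimize the largest distance from a point to its nearest center. The sequential problem is settled: there are simple 2-approximations, and no smaller ratio is possible unless $\mathrm{P}=\mathrm{NP}$ \cite{Gon85,HS85}.

We consider the problem in the \emph{Massively Parallel Computation (MPC)} model \cite{KSV10,GSZ11}. The input is spread over machines with $s$ words of \emph{local space} each, and their combined memory is the \emph{global space}. In one round every machine computes on its own data and then sends and receives at most $s$ words. The main cost is the number of rounds. We work in the \emph{low-local-space} regime $s=\Oh(n^\delta)$, where $\delta\in(0,1)$ is an arbitrary constant.

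When $k$ is much smaller than $s$, the data can be shrunk to a summary that fits on one machine. When $k\gg s$, not even the solution fits on one machine. For this case Bateni et al.~\cite{BEFM21} gave an $\Oh(\log\log n)$-round $\Oh(\log\log\log n)$-approximation with $k+o(k)$ centers in Euclidean spaces of constant dimension. Coy, Czumaj and Mishra~\cite{CCM23} improved the ratio to $\Oh(\log^* n)$. They asked how far the rounds, the ratio and the number of centers can be reduced, and noted that their method needs locality-sensitive hashing and bounded doubling dimension. Czumaj, Gao, Ghaffari and Jiang~\cite{CGGJ25} then obtained, in $\Oh(1)$ rounds, ratio $2+\eps$ in low dimension and ratio $\Oh(\log n/\log\log n)$ in high dimension. For Euclidean $k$-median and $k$-means, a constant ratio in a constant number of rounds is now known~\cite{CJJLW26}.

This leaves the problem in its classical generality: \emph{how many rounds are needed to approximate $k$-center in an arbitrary metric?} We show that the answer is not a constant.

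\begin{theo}[\bf Main result]\label{thm:informal}
In low-local-space MPC, metric $k$-center has a $25$-approximation in $\Oh(\log\log\log n)$ rounds and an $\Oh(\log\log n)$-approximation in $\Oh(1)$ rounds. Under the 1-vs-2 cycles conjecture, every constant approximation needs $\Omega(\log\log\log n)$ rounds, and every constant-round algorithm has ratio $\Omega(\log\log n/\log\log\log n)$.
\end{theo}

\begin{rem}
Some assumption is to be expected in the lower bounds, since an unconditional super-constant bound for a polynomial-time problem in this regime would separate $\mathrm{NC}^1$ from $\mathrm{P}$ \cite{RVW18}. We make no assumption on the algorithm. In particular, it need not be component-stable.
\end{rem}

\subsection{Related work}

Constant-round constant approximations for general metrics are known when the local space is $\Omega(k)$ \cite{EIM11,MKCWM15,HZ23}. For large $k$, recent work extends geometric hashing to doubling metrics \cite{BFOSS26}.

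In a general metric the standard route to $k$-center is through \emph{ruling sets}. A $\beta$-ruling set of a graph is an independent set that is within $\beta$ hops of every vertex, and an algorithm for it gives an $\Oh(\beta)$-approximation. Kothapalli, Pai and Pemmaraju~\cite{KPP20} compute a $\beta$-ruling set in $\Oh(\beta\log^{1/(2^{\beta+1}-2)}n\cdot\log\log n)$ low-local-space rounds. Thus a constant ratio was known in $(\log n)^{\Theta(1)}$ rounds, and ratio $\Oh(\log\log\log n)$ in $\Oh(\log\log n\cdot\log\log\log n)$ rounds. Cohen-Addad, Kuhn and Parsaeian~\cite{CKP26} list even $\poly(\log\log n)$ rounds for $\Oh(1)$-ruling sets as open. A bound of $\Oh(\log\log\log n)$ rounds is known for graphs of arboricity $2^{\poly(\log\log n)}$ \cite{BLMU26}.

In the LOCAL model, randomized $\beta$-ruling sets need $\Omega(\log\log n/(\beta\log\log\log n))$ rounds \cite{BBO20,BBKO22}. Such bounds carry over, conditionally, to component-stable MPC algorithms \cite{GKU19,CDP21}. This says nothing about $k$-center, because centers need not be independent and the budget $k$ is shared by all components. We know of no earlier super-constant round lower bound for $k$-center that holds for every constant ratio.

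\subsection{Technical contributions}

\paragraph{Upper bound.} Repeated sampling, as in \cite{GV07,BEFM21,CCM23}, takes the square root of the local density in each step. It also moves every point to a new representative, so the radius grows with the number of steps. We avoid this growth. We sample whole clusters, an idea familiar from spanners \cite{BS07}, and then choose fresh representatives inside the clusters. A point with many representatives nearby is covered at once. The remaining points form a sparser clustering of the \emph{same} radius. After $\Oh(\log\log\log n)$ steps the clustering is so sparse that all further steps can be simulated by graph exponentiation \cite{LW10}.

\paragraph{Lower bound.} We build two metric spaces $X_A$ and $X_B$ that agree on a large ball around a common root. Each can be covered by few clusters of small diameter. The space $X_A$ is invariant under a group $A$, and $X_B$ under a group $B$, and both groups are much larger than the number of clusters. Because of this symmetry, an algorithm with few centers must serve the root from one part of the ball in $X_A$, and from the complementary part in $X_B$. Its output near the root therefore reveals information stored far away. As in \cite{GKU19}, we lay the spaces out along paths, and use the revealed information to shorten the paths.

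The metric comes from Rolli's quasimorphisms \cite{Rol09}, with values in a free group under its cancellation norm \cite{BGKM16}. To keep the spaces small we prove that every long reduced word has a suffix of large norm. The counting in that proof is inspired by an argument of Frid, Puzynina and Zamboni~\cite{FPZ13} on palindromic length.

\subsection{Notation and preliminaries}

The input is an integer $k<n$ and the distance matrix of an $n$-point metric space $(P,d)$. Distances are integers of $\Oh(\log n)$ bits. Let $\cost(P,S)=\max_{p\in P}d(p,S)$, and let $\opt\ge1$ be its minimum over $S\subseteq P$ with $|S|\le k$.

\begin{defi}[\bf Approximation]
A set $S\subseteq P$ is a \emph{$(\beta,\gamma)$-approximation} if $\cost(P,S)\le\beta\cdot\opt$ and $|S|\le\gamma k$. For $\gamma=1$ we call it a \emph{$\beta$-approximation}.
\end{defi}

The graph $G_r$ joins two points of $P$ when their distance is at most $r$. Logarithms are binary, and
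\[
\lambda=\lambda(n)=\log\log n/\log\log\log n .
\]
``With high probability'' (w.h.p.) means with probability $1-n^{-c}$ for any desired constant $c$. Sorting, prefix sums and broadcasting take $\Oh(1)$ MPC rounds and linear global space \cite{GSZ11}.

In a $t$-round \emph{LOCAL algorithm}, the output of a vertex is a function of the identifiers, inputs, random bits and incident edges of the vertices within $t$ hops. We use two known algorithms. Both need only $\poly(\log n)$ random bits per vertex.

\begin{pro}\label{pro:local}
On graphs with at most $n$ vertices, there are LOCAL algorithms that w.h.p.\ compute
\begin{enumerate}[label=(\roman*),nosep]
\item a maximal independent set in $\Oh(\log\Delta)+\poly(\log\log n)$ rounds, where $\Delta$ is the maximum degree \cite{Gha16,RG20};
\item a $t$-ruling set in $t$ rounds, for some $t=\Oh(\log\log n)$ \cite{GV07,SEW13}.
\end{enumerate}
\end{pro}

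\begin{conj}[\bf 1-vs-2 cycles, see \cite{RVW18,GKU19}]\label{conj}
For every constant $\delta<1$, an MPC algorithm with local space $\Oh(q^\delta)$ and $\poly(q)$ machines needs $\Omega(\log q)$ rounds to distinguish w.h.p.\ one cycle of length $q$ from two cycles of length $q/2$.
\end{conj}

\subsection{Our results --- detailed bounds}

Throughout, $\delta\in(0,1)$ is a constant and the local space is $\Oh(n^\delta)$.

\begin{theo}[\bf Upper bounds]\label{thm:upper}
There are MPC algorithms with global space $\Oh(n^2\log n)$ that w.h.p.\ compute a $25$-approximation for metric $k$-center in $\Oh(\log\log\log n)$ rounds, and an $\Oh(\log\log n)$-approximation in $\Oh(1)$ rounds.
\end{theo}

The global space is within a logarithmic factor of the input size.

\begin{theo}[\bf Lower bound]\label{thm:lower}
Assume Conjecture~\ref{conj}, and let $1\le\beta=o(\lambda)$. An MPC algorithm with polynomial global space that finds a $(\beta,2^{\sqrt{\log n}})$-approximation for metric $k$-center with probability at least $2/3$ needs $\Omega(\log(\lambda/\beta))$ rounds. This holds even if all distances are integers of size at most $6\beta+1$.
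\end{theo}

These two theorems give Theorem~\ref{thm:informal}. They also show that the round complexity is $\Theta(\log\log\log n)$ for every ratio $25\le\beta\le(\log\log n)^{1-\eps}$, where $\eps>0$ is any constant. The same methods give two results on ruling sets.

\begin{cor}[\bf Ruling sets in MPC]\label{cor:mpc}
Under Conjecture~\ref{conj}, for $12\le\beta\le(\log\log n)^{1-\eps}$, computing a $\beta$-ruling set of a general graph w.h.p.\ with polynomial global space takes $\Theta(\log\log\log n)$ MPC rounds.
\end{cor}

\begin{cor}[\bf Ruling sets in LOCAL]\label{cor:local}
If a $t$-round LOCAL algorithm finds a $\beta$-ruling set of every $n$-vertex graph with probability at least $2/3$, then $t+\beta=\Omega(\lambda)$.
\end{cor}

Corollary~\ref{cor:local} is unconditional. For general graphs it removes the factor $1/\beta$ from the bound of \cite{BBKO22}, and it shows that Proposition~\ref{pro:local}(ii) is optimal up to a factor $\Oh(\log\log\log n)$.

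\subsection{Organization of the paper}

Section~\ref{sec:over} derives the main results from three technical theorems. Sections~\ref{sec:refine} and~\ref{sec:main} contain the algorithms. Section~\ref{sec:pair} constructs the hard metrics, and Section~\ref{sec:compose} gives the reduction. Section~\ref{sec:conc} lists what remains open.

\section{Technical overview}\label{sec:over}

\begin{theo}[\bf Main technical theorem: constant radius]\label{thm:ruling}
For every constant $\rho\in(0,1]$, a $12$-ruling set of an $n$-vertex graph $G=(V,E)$ can be computed w.h.p.\ in $\Oh(\log\log\log n)$ MPC rounds with global space $\Oh(|E|+n^{1+\rho})$.
\end{theo}

\begin{theo}[\bf Main technical theorem: constant time]\label{thm:fast}
Given the distance matrix and $r>0$, an independent set $I$ of $G_r$ with $\cost(P,I)=\Oh(r\log\log n)$ can be computed w.h.p.\ in $\Oh(1)$ MPC rounds with global space $\Oh(n^2)$.
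\end{theo}

\begin{theo}[\bf Main technical theorem: the reduction]\label{thm:compose}
Let $1\le\beta=o(\lambda)$, and let $\cA$ be an $R$-round algorithm with the guarantees in Theorem~\ref{thm:lower}, where $R\ge 1$. For all large $n$ there is an integer $h=\Theta(\lambda/\beta)$ with the following property. For every $m\le n/2^{(\log n)^{4/5}}$, the product of $h$ given permutations of $[m]$ can be computed w.h.p.\ in $\Oh(R)$ rounds with local space $\Oh(n^\delta)$ and global space $\poly(n)$.
\end{theo}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We use the threshold method of \cite{HS85}. Let $r$ range over the $\Oh(\log n)$ powers of $25/24$, from $1$ to the first one that exceeds twice the diameter. For all $r$ in parallel, compute an independent set $I_r$ of $G_r$ with $\cost(P,I_r)\le\beta r$. Return $I_r$ for the least $r$ with $|I_r|\le k$.

If $r\ge2\,\opt$, each optimal cluster is a clique of $G_r$, so $|I_r|\le k$. Hence the chosen $r$ is at most $\frac{25}{12}\opt$, and the ratio is $\frac{25}{12}\beta$. Theorem~\ref{thm:ruling} gives $\beta=12$, and Theorem~\ref{thm:fast} gives $\beta=\Oh(\log\log n)$.
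\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $q$ be the largest even integer with $2q\le n/2^{(\log n)^{4/5}}$, and take an instance of the 1-vs-2 cycles problem on $q$ vertices. Let $\pi$ be the permutation of its $2q$ oriented edges that maps $(u,v)$ to $(v,w)$, where $w\ne u$ is the other neighbor of $v$. There are two cycles exactly when $\pi^{q/2}$ is the identity.

We compute $\pi^{q/2}$ by Horner's rule in base $h$. Starting from $\theta=\mathrm{id}$, each digit $j$ of $q/2$ replaces $\theta$ by $\theta^h\pi^j$. This takes three applications of Theorem~\ref{thm:compose}, padded with identity permutations. The total is $\Oh(R\log q/\log h)$ rounds. As $n=q^{1+o(1)}$, the local space is $\Oh(q^{\delta'})$ for a constant $\delta'<1$. Conjecture~\ref{conj} now gives $R=\Omega(\log h)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mpc}]
The upper bound is Theorem~\ref{thm:ruling}. By the proof of Theorem~\ref{thm:upper}, a $\beta$-ruling set algorithm gives a $3\beta$-approximation with $\Oh(1)$ extra rounds, so Theorem~\ref{thm:lower} applies.
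\end{proof}

\subsection{Overview of the proofs of the technical theorems}

\subsubsection*{\textsc{Refine} and \textsc{Sparsify}}
\textsc{Refine} receives clusters of radius $3$, each adjacent to at most $K$ clusters. It covers some vertices by a set of low degree. It regroups the others into clusters of radius $3$, each adjacent to $\Oh(\sqrt K\log n)$ clusters. \textsc{Sparsify} repeats this $\Oh(\log\log n)$ times.

\subsubsection*{\textsc{Ruling-Set} and \textsc{Gather-And-Solve}}
Both begin by reducing the degree to $n^\eps$. \textsc{Ruling-Set} then runs \textsc{Sparsify} exponentially faster than in LOCAL. \textsc{Gather-And-Solve} first covers every point whose metric ball of radius $\Oh(r\log\log n)$ is crowded. The remaining balls are small, and the distance matrix lets us collect them in $\Oh(1)$ rounds.

\subsubsection*{\textsc{Compose}}
The spaces $X_A$ and $X_B$ agree up to distance $\Theta(\lambda)$ from the root. We cut them into layers of width $\Theta(\beta)$ and glue consecutive layers along the given permutations. Only the last layer says which of the two spaces a copy is. The centers in the first layer reveal this, and so a bit travels across $\Theta(\lambda/\beta)$ permutations in one call to $\cA$.

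\section{Refine and Sparsify}\label{sec:refine}

In this section $J$ is a graph with at most $n$ vertices, and distances are hop distances in $J$. Let $L=C_0\log n$ for a large constant $C_0$.

\begin{defi}[\bf Configuration]
A \emph{configuration} is a set $U\subseteq V(J)$ with a map $c:U\to V(J)$ such that every $v\in U$ is within distance $3$ of $c(v)$. Its \emph{clusters} are the nonempty fibers of $c$. Two clusters \emph{touch} if they are equal or joined by an edge. The configuration is \emph{$K$-sparse} if every cluster touches at most $K$ clusters.
\end{defi}

\begin{algo}[\textsc{Refine}$(U,c,K)$]\leavevmode
\begin{enumerate}[nosep]
\item Sample each cluster independently with probability $K^{-1/2}$. Let $Y_1$ be the union of the sampled clusters. Let $Y_2$ consist of the vertices of $U$ that are neither in $Y_1$ nor adjacent to it.
\item For each cluster $Q$, choose a maximal subset of $Q\cap(Y_1\cup Y_2)$ with pairwise distances at least $3$. Let $Z$ be the union of these subsets.
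\item Form $S$ by sampling each vertex of $Z$ independently with probability $K^{-1/2}$.
\item Let $U'$ consist of the vertices of $U$ at distance more than $10$ from $S$. For $v\in U'$, let $c'(v)$ be a nearest vertex of $Z$. Return $Z$, $S$ and $(U',c')$.
\end{enumerate}
\end{algo}

This takes $\Oh(1)$ LOCAL rounds, with the vertex $c(v)$ acting for the cluster of $v$.

\begin{lem}[\bf Guarantee of \textsc{Refine}]\label{lem:refine}
If $(U,c)$ is $K$-sparse and $K\ge1$, then w.h.p.:
\begin{enumerate}[label=(\roman*),nosep]
\item every vertex of $U$ is within distance $3$ of $Z$, and $J[Z]$ has maximum degree at most $L\sqrt K$;
\item $J[S]$ has maximum degree at most $6L$;
\item $(U',c')$ is an $L\sqrt K$-sparse configuration.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Every vertex of $U$ is within distance $1$ of $Y_1\cup Y_2$. By maximality, every vertex of $Y_1\cup Y_2$ is within distance $2$ of $Z$.

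Two neighbors of a vertex are at distance at most $2$, so $z\in Z$ has at most one $Z$-neighbor in each cluster. It is therefore enough to count clusters. Let $z\in Y_1$. No edge joins $Y_1$ to $Y_2$, so the $Z$-neighbors of $z$ lie in sampled clusters that touch the cluster of $z$. For any fixed cluster, the expected number of sampled clusters touching it is at most $\sqrt K$. By Lemma~\ref{lem:chernoff} this number is at most $L\sqrt K$ for all clusters w.h.p.

Now let $z\in Y_2$. No cluster meeting the closed neighborhood of $z$ was sampled. For a vertex whose closed neighborhood meets more than $L\sqrt K$ clusters, this has probability at most $e^{-L}$. A union bound completes (i).

(ii) Given (i), a vertex of $Z$ has at most $L$ neighbors in $S$ in expectation. Apply Lemma~\ref{lem:chernoff}.

(iii) By (i), $(U',c')$ is a configuration. A vertex with more than $L\sqrt K$ vertices of $Z$ within distance $10$ remains in $U'$ with probability at most $e^{-L}$. So w.h.p.\ $U'$ has no such vertex. Fix a new cluster and a vertex $v$ in it. If another new cluster touches it, the center of that cluster is a vertex of $Z$ within distance $6+1+3=10$ of $v$. The same holds for the center of $v$ itself. This proves (iii).
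\end{proof}

\begin{algo}[\textsc{Sparsify}$(J)$]
Let $K_i=L^2n^{2^{-i}}$ and $\tau=\lceil\log\log n\rceil$. Start with $U_0=V(J)$ and singleton clusters.
\begin{enumerate}[nosep]
\item For $i=1,\dots,\tau$, call \textsc{Refine}$(U_{i-1},c_{i-1},K_{i-1})$. Let $S_i$ be its sample and $(U_i,c_i)$ its configuration.
\item Call \textsc{Refine}$(U_\tau,c_\tau,K_\tau)$, and let $S_{\tau+1}$ be its set $Z$. Return $S_1\cup\dots\cup S_{\tau+1}$.
\end{enumerate}
\end{algo}

\begin{lem}[\bf Guarantee of \textsc{Sparsify}]\label{lem:sparsify}
\textsc{Sparsify} takes $\Oh(\log\log n)$ LOCAL rounds, and the following hold w.h.p.
\begin{enumerate}[label=(\roman*),nosep]
\item For each $i\le\tau$, the configuration $(U_i,c_i)$ is $K_i$-sparse. The set $S_1\cup\dots\cup S_i$ induces maximum degree $\Oh(\log n)$, has no edge to $U_i$, and is within distance $10$ of every vertex outside $U_i$.
\item The output induces maximum degree $\Oh(\log^2n)$ and is within distance $10$ of every vertex.
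\end{enumerate}
\end{lem}

\begin{proof}
We have $K_0\ge n$ and $L\sqrt{K_{i-1}}=K_i$, so sparsity follows from Lemma~\ref{lem:refine}(iii) by induction. The set $U_i$ contains all later sets $S_j$ and is at distance more than $10$ from $S_i$. Hence no edge joins two different sets $S_j$, and (i) follows from Lemma~\ref{lem:refine}(ii). Since $K_\tau\le2L^2$, Lemma~\ref{lem:refine}(i) shows that $S_{\tau+1}$ induces degree $\Oh(L^2)$ and is within distance $3$ of all of $U_\tau$.
\end{proof}

\section{The main algorithms}\label{sec:main}

Let $\eps>0$ be a sufficiently small constant multiple of $\min\{\delta,\rho\}$, with $\rho=1$ in Theorem~\ref{thm:fast}. We need two standard tools. The first is the sampling scheme of \cite{KP12}.

\begin{lem}[\bf Degree reduction]\label{lem:degree}
In $\Oh(1)$ MPC rounds and linear global space, one can w.h.p.\ find a dominating set $V_0$ of $G$ such that $G[V_0]$ has maximum degree at most $n^\eps$.
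\end{lem}

\begin{proof}
Let $q=\lceil2/\eps\rceil$. In step $i=1,\dots,q$, sample each remaining vertex with probability $n^{i/q-1}$, add the sample to $V_0$, and delete it together with its neighbors. Step $q$ samples everything that remains, so $V_0$ is dominating. After step $i$, w.h.p.\ each remaining vertex has at most $Ln^{1-i/q}$ remaining neighbors, since otherwise one of them would have been sampled. So each sample induces degree $\Oh(Ln^{1/q})\le n^\eps$ w.h.p. No edge joins two different samples. Each step is implemented by sorting the edges.
\end{proof}

The second is graph exponentiation \cite{LW10}, applied to a quotient graph.

\begin{lem}[\bf Simulation]\label{lem:sim}
Let the vertices of a graph be partitioned into parts, and call two parts adjacent if an edge joins them. Suppose that, for every part, the parts within $t+1$ steps of it hold at most $M$ words in total, counting vertices, incident edges, inputs and random bits. If $M^2\le n^{\min\{\delta,\rho\}}$, then a $t$-round LOCAL algorithm can be simulated in $\Oh(\log(t+1))$ MPC rounds with global space $\Oh(n^{1+\rho})$.
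\end{lem}

\begin{proof}
Draw the random bits in advance. Each part first collects its ball of radius $1$ in the quotient graph. It then repeatedly doubles the radius, up to $t+1$, by requesting balls from the parts it already knows. A part requests at most $M$ balls of size at most $M$. By symmetry of distance, it also answers at most $M$ requests. The final ball determines the outputs of all vertices of the part.
\end{proof}

\begin{algo}[\textsc{Ruling-Set}$(G)$]\leavevmode
\begin{enumerate}[nosep]
\item Compute $V_0$ by Lemma~\ref{lem:degree}, and let $H=G[V_0]$.
\item Run the first $\tau'=\lceil2\log\log\log n\rceil$ iterations of \textsc{Sparsify}$(H)$. Let $S'$ be the union of their samples, and let $(U,c)$ be the last configuration.
\item Compute $S''=\textsc{Sparsify}(H[U])$.
\item Return a maximal independent set of $H[S'\cup S'']$.
\end{enumerate}
\end{algo}

\begin{proof}[Proof of Theorem~\ref{thm:ruling}]
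By Lemma~\ref{lem:sparsify}, $S'\cup S''$ is within $10$ hops of every vertex of $H$ and induces degree $\Oh(\log^2n)$. Steps 1 and 4 add one hop each, so the output is a $12$-ruling set.

Each iteration of Step 2 is an $\Oh(1)$-round LOCAL algorithm on a graph of degree at most $n^\eps$. Lemma~\ref{lem:sim}, with singleton parts and $M=n^{\Oh(\eps)}$, simulates it in $\Oh(1)$ rounds.

Step 3 is a LOCAL algorithm on $H[U]$ with $t=\Oh(\log\log n)$ rounds. We apply Lemma~\ref{lem:sim} with the clusters of $(U,c)$ as parts. A cluster has $\Oh(n^{3\eps})$ vertices, and it touches at most $K_{\tau'}\le L^2n^{1/(\log\log n)^2}$ clusters. So there are at most $K_{\tau'}^{\,t+1}=n^{o(1)}$ clusters within $t+1$ steps of it, and $M=n^{5\eps}$ suffices. The simulation takes $\Oh(\log\log\log n)$ rounds.

By Proposition~\ref{pro:local}(i), Step 4 takes $\poly(\log\log n)$ LOCAL rounds. Balls of that radius in a graph of degree $\Oh(\log^2n)$ have size $n^{o(1)}$. So Lemma~\ref{lem:sim}, with singleton parts, again needs $\Oh(\log\log\log n)$ rounds.
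\end{proof}

\begin{algo}[\textsc{Gather-And-Solve}$(P,r)$]
Let $t$ be as in Proposition~\ref{pro:local}(ii), and let $\Delta=\lfloor n^\eps\rfloor$.
\begin{enumerate}[nosep]
\item Apply Lemma~\ref{lem:degree} to $G_r$, and let $H=G_r[V_0]$.
\item Sample each vertex of $H$ with probability $1/(\Delta+1)$. Let $I_0$ consist of the sampled vertices with no sampled neighbor.
\item Let $U=\{v\in V_0: d(v,I_0)>tr\}$. Compute a $t$-ruling set $I_1$ of $H[U]$, and return $I_0\cup I_1$.
\end{enumerate}
\end{algo}

\begin{proof}[Proof of Theorem~\ref{thm:fast}]
No edge joins $I_0$ to $U$, so the output is independent. Its cost is at most $(t+1)r$.

It remains to implement Step 3. A vertex joins $I_0$ with probability at least $1/(e(\Delta+1))$. These events are independent for vertices that are pairwise at least $3$ hops apart in $H$. Any set of $M_0=(\Delta+1)^3L$ vertices contains $(\Delta+1)L$ such vertices, so it misses $I_0$ with probability at most $e^{-L/e}$. Hence w.h.p.\ every $v\in U$ has fewer than $M_0$ vertices of $V_0$ within metric distance $tr$.

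Each $v\in U$ reads off the vertices of $U$ within this distance from its row of the matrix, and fetches their incident edges and random bits. This is at most $n^{5\eps}$ words, and by symmetry $v$ answers fewer than $M_0$ requests. The data contains the $t$-hop neighborhood of $v$ in $H[U]$, so the output of $v$ can be computed on one machine. All of this takes $\Oh(1)$ rounds.
\end{proof}

\section{The hard pair}\label{sec:pair}

Let $F$ be the free group on $\mathsf a,\mathsf b$. Its \emph{letters} are $\mathsf a^{\pm1},\mathsf b^{\pm1}$, and a word is \emph{reduced} if no letter is next to its inverse. For $g\in F$, let $\nm g$ be the least number of conjugates of letters whose product is $g$. This norm is subadditive, invariant under inversion and conjugation, and zero only at the identity. We use the following description of it.

\begin{pro}[\cite{BGKM16}]\label{pro:cancel}
For every word $w$, the norm $\nm w$ equals the least number of letters whose deletion leaves a word representing the identity. Equivalently, it is the least number of unmatched letters in a noncrossing matching of letters of $w$ to their inverses. It can be computed in polynomial time.
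\end{pro}

The size of our instances is controlled by the next lemma, which we prove at the end of the section.

\begin{lem}[\bf Long words have a suffix of large norm]\label{lem:word}
There is a constant $C$ such that, for every integer $T\ge2$, a reduced word all of whose suffixes have norm at most $T$ has length at most $T^{CT}$.
\end{lem}

Let $f\ge3$ be odd, let $A$ and $B$ be two copies of the cyclic group of order $f$, and let $\Gamma=A*B$ be their free product. Every $x\in\Gamma$ has a unique \emph{normal form} $g_1g_2\cdots g_j$, whose \emph{syllables} $g_i$ are non-identity elements taken alternately from $A$ and $B$. Since $f$ is odd, we can give each syllable a sign $\sigma(g)=\pm1$ with $\sigma(g^{-1})=-\sigma(g)$.

Define $\varphi(x)\in F$ by replacing each syllable $g\in A$ with $\mathsf a^{\sigma(g)}$, and each syllable $g\in B$ with $\mathsf b^{\sigma(g)}$. The resulting word is reduced, and $\varphi(x^{-1})=\varphi(x)^{-1}$. Put
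\[
\ell(x)=\nm{\varphi(x)},\qquad d_\Gamma(x,y)=\ell(x^{-1}y)+3\quad(x\ne y),\qquad d_\Gamma(x,x)=0 .
\]

\begin{lem}\label{lem:metric}
The function $d_\Gamma$ is a metric invariant under left multiplication. It satisfies $|\ell(x)-\ell(y)|\le d_\Gamma(x,y)$. If $\varphi(x)=\varphi(y)$, then $d_\Gamma(x,y)\le6$.
\end{lem}

\begin{proof}
We first show, following \cite{Rol09}, that
\begin{equation}\label{eq:qm}
\varphi(xy)=\varphi(x)\varphi(y)\,e\quad\text{for some $e\in F$ with }\nm e\le3 .
\end{equation}
Split the normal forms as $x=x'v$ and $y=v^{-1}y'$, with $v$ as long as possible. Then $\varphi(x)\varphi(y)=\varphi(x')\varphi(y')$ and $xy=x'y'$. If the concatenation $x'y'$ is a normal form, take $e=1$. Otherwise the last syllable of $x'$ and the first syllable of $y'$ merge into one non-identity syllable. So $\varphi(xy)$ arises from $\varphi(x')\varphi(y')$ by replacing two adjacent letters with one, and $e$ is conjugate to a product of three letters.

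By \eqref{eq:qm}, $\ell(xy)\le\ell(x)+\ell(y)+3$. Together with $\ell(x^{-1})=\ell(x)$, this gives the metric axioms and the bound on $|\ell(x)-\ell(y)|$. Left invariance is immediate. If $\varphi(x)=\varphi(y)$, then \eqref{eq:qm} gives $\ell(x^{-1}y)\le3$.
\end{proof}

\begin{defi}[\bf The hard pair]
Fix an integer $T\ge2$. Let $W$ be the set of $x\in\Gamma$ such that every suffix $y$ of the normal form of $x$, including $x$ itself, has $\ell(y)\le T$. For $\cG\in\{A,B\}$, let
\[
X_\cG=\{gx: g\in\cG,\ x\in W\},
\]
with the metric $d_\Gamma$. The identity $1\in W$ is the \emph{root}. A point of $X_\cG$ is \emph{misleading} if its normal form does not begin with a syllable from $\cG$.
\end{defi}

\begin{lem}[\bf Guarantee of the hard pair]\label{lem:pair}
Let $N=\lfloor T^{CT}\rfloor$ and $\kappa=2^{N+3}$. For $\cG\in\{A,B\}$:
\begin{enumerate}[label=(\roman*),nosep]
\item $|X_\cG|\le2f^{N+1}$, and $X_\cG$ is a union of at most $\kappa$ sets of diameter at most $6$;
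\item $\{x\in X_\cG:\ell(x)\le T\}=W$;
\item $\cG$ acts on $X_\cG$ by isometries. Every orbit has $f$ points, exactly one of which is misleading.
\end{enumerate}
\end{lem}

\begin{proof}
(i) By Lemma~\ref{lem:word}, elements of $W$ have at most $N$ syllables, so elements of $X_\cG$ have at most $N+1$. There are at most $2f^{N+1}$ such elements, and $\varphi$ takes at most $2^{N+3}$ values on them. Each fiber of $\varphi$ has diameter at most $6$.

(ii) Clearly $W$ is contained in the left-hand side. Conversely, let $g\in\cG$ and $x\in W$. Left multiplication by $g$ can only add, change or remove the first syllable. So every proper suffix of $gx$ is a suffix of $x$. If also $\ell(gx)\le T$, then $gx\in W$.

(iii) The action is left multiplication, and its orbits are the cosets $\cG x$. A coset consists of one element $x_0$ that does not begin with a syllable from $\cG$, and the $f-1$ elements $gx_0$ with $g\ne1$, which do.
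\end{proof}

Note that $\kappa$ does not depend on $f$, so we are free to take $f\gg\kappa$.

\subsection*{Proof of Lemma~\ref{lem:word}}

Call a reduced word $z$ a \emph{core} if it is a single letter, or a concatenation $z_1z_2$ of nonempty words with $\nm{z_1}+\nm{z_2}=\nm z$. Every nonempty reduced word has norm at least $1$.

\begin{cl}\label{cl:core}
Every nonempty reduced word $w$ is a concatenation $uzu^{-1}$, where $u$ may be empty and $z$ is a core with $\nm z=\nm w$.
\end{cl}

\begin{proof}
Take an optimal matching as in Proposition~\ref{pro:cancel}. Remove the first and last letters for as long as they are matched to each other. The remainder $z$ is conjugate to $w$, and it is nonempty because $w$ is reduced. If $|z|\ge2$, cut $z$ after its first letter if that letter is unmatched, and after its partner otherwise. Both pieces are nonempty and no matched pair crosses the cut. So $\nm{z_1}+\nm{z_2}\le\nm w=\nm z$, and subadditivity gives equality.
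\end{proof}

\begin{cl}\label{cl:period}
If a nonempty reduced word $w$ has period $p$ and norm $t$, then $|w|\le(4t-2)p$.
\end{cl}

\begin{proof}
We use induction on $t$. Write $w=uzu^{-1}$ as in Claim~\ref{cl:core}. Suppose $|u|\ge p$, and let $v$ be the prefix of $u$ of length $p$. Then $v^{-1}$ is also a subword of $w$ of length $p$, so it is a cyclic shift of $v$. This is impossible, as no nontrivial element of a free group is conjugate to its inverse. Hence $|u|<p$.

If $z$ is a letter, then $|w|\le2p$. Otherwise $z_1$ and $z_2$ have period $p$ and positive norms summing to $t$. By induction, $|w|\le2p+(4t-4)p$.
\end{proof}

Now let $w$ satisfy the hypothesis of the lemma, and let $N\ge2$ denote its length. After inverting $w$, we may assume that all its \emph{prefixes} have norm at most $T$. Then every subword has norm at most $2T$. If a word $v$ has two occurrences at distance $p<|v|$, their union has period $p$, so $|v|\le8Tp$ by Claim~\ref{cl:period}. Thus
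\begin{equation}\label{eq:spacing}
\text{distinct occurrences of a word $v$ in $w$ are at least $|v|/(8T)$ apart.}
\end{equation}

For $0\le i<j\le N$, let $w[i,j]=w_{i+1}\cdots w_j$. An \emph{$x$-interval} is a set of $x$ consecutive integers. For a set $I$, define
\[
E_t(I)=\{j:\ \nm{w[i,j]}=t\text{ for some }i\in I\text{ with }0\le i<j\le N\}.
\]
Let $\mu_t$ be the least number such that, for every $x\ge1$ and every $x$-interval $I$, the set $E_t(I)$ can be covered by $\mu_t$ many $x$-intervals. Define $\nu_t$ in the same way, but allowing only subwords $w[i,j]$ that are cores. A core of norm $1$ is a letter, and a core of larger norm splits into two words. So
\begin{equation}\label{eq:rec}
\nu_1\le1,\qquad \nu_t\le\sum_{t'=1}^{t-1}\mu_{t'}\mu_{t-t'}\quad(t\ge2).
\end{equation}

\begin{cl}\label{cl:count}
$\mu_t\le M\nu_t$, where $M=102\,T\log N$.
\end{cl}

\begin{proof}
Fix an $x$-interval $I$ with largest element $i_0$. Let $i\in I$, and let $w[i,j]=uzu^{-1}$ with $z$ a core of norm $t$. Let $y$ be the least of $x,2x,4x,\dots$ such that $|u|<2y$. We bound the possible values of $j$ separately for each $y$.

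The core $z$ starts in the $3y$-interval that begins at $\min I$. So it ends in one of $\nu_t$ fixed $3y$-intervals, and $j$ lies in one of $\nu_t$ fixed $5y$-intervals. For $y=x$, these are covered by $5\nu_t$ many $x$-intervals.

Now let $y\ge2x$. Then $y\le|u|\le N$, so there are at most $\log N$ such values of $y$. The word $v=w[i_0,i_0+y/2]$ depends only on $I$ and $y$. It lies inside $u$, because $0\le i_0-i<x\le y/2$. Hence an occurrence of $v^{-1}$ ends at the position $j'=j-(i_0-i)$, and $j$ lies in the $x$-interval beginning at $j'$. The position $j'$ lies in one of $\nu_t$ fixed $6y$-intervals. By \eqref{eq:spacing}, each of these contains the ends of at most $96T+1\le97T$ occurrences of $v^{-1}$. So $97T\nu_t$ many $x$-intervals suffice for this $y$.

In total, $\mu_t\le(5+97T\log N)\nu_t\le M\nu_t$.
\end{proof}

By \eqref{eq:rec}, Claim~\ref{cl:count} and induction, $\mu_t\le M^{2t-1}\mathrm{Cat}_{t-1}\le(2M)^{2t}$, where $\mathrm{Cat}_j\le4^j$ is the $j$-th Catalan number. Take $I=\{0\}$. Each of the $N$ nonempty prefixes has norm between $1$ and $T$, so
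\[
N\le\sum_{t=1}^T\mu_t\le T\,(204\,T\log N)^{2T}.
\]
Thus $\log N=\Oh(T\log T+T\log\log N)$, which implies $\log N=\Oh(T\log T)$. \qed

\section{Compose}\label{sec:compose}

We now prove Theorem~\ref{thm:compose}. With $C$ from Lemma~\ref{lem:word}, set
\[
T=\lfloor\lambda/(4C)\rfloor,\qquad D=\lfloor6\beta\rfloor+1,\qquad h=\lfloor T/D\rfloor,\qquad\gamma=2^{\sqrt{\log n}}.
\]
Then $h=\Theta(\lambda/\beta)$. Also $CT\log T\le\frac14\log\log n$, so $N\le(\log n)^{1/4}$ in Lemma~\ref{lem:pair}. Let $f$ be the least odd integer that is at least $30\gamma\kappa$. Then $\log f=\Oh(\sqrt{\log n})$, and
\begin{equation}\label{eq:size}
|X_A|,\ |X_B|\le2^{\Oh((\log n)^{3/4})} .
\end{equation}
In particular, every machine can list both spaces and evaluate $d_\Gamma$ on its own.

Let $\pi_1,\dots,\pi_h$ be the given permutations of $[m]$. For $v\in[m]$, write $v_0=v$ and $v_j=\pi_j(v_{j-1})$. It is enough to solve the following task: given \emph{types} $\chi:[m]\to\{A,B\}$, find $\chi(v_h)$ for every $v$. Solving it in parallel for each bit of the identifiers yields $v_h$.

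We first add a second copy of $[m]$, with the same permutations and the opposite types. The ground set $V$ then has exactly $m$ elements of each type.

\begin{algo}[\textsc{Compose}$(\pi_1,\dots,\pi_h,\chi)$]\leavevmode
\begin{enumerate}[nosep]
\item For $0\le j<h$ and $v\in V$, create the points $(j,v,x)$ with $x\in W$ and $jD\le\ell(x)<(j+1)D$. For $v\in V$, also create the points $(h,v,x)$ with $x\in X_{\chi(v)}$ and $\ell(x)\ge hD$.
\item Give distance $\min\{d_\Gamma(x,y),D\}$ to all pairs of the form $\{(j,v,x),(j,v,y)\}$ and all pairs of the form $\{(j-1,v,x),(j,\pi_j(v),y)\}$. Give distance $D$ to all other pairs of distinct points.
\item Add padding points until there are $n$ points. They are at distance $1$ from each other and at distance $D$ from the rest.
\item Number the points by a uniformly random bijection to $[n]$. Run $\cA$ on the resulting distance matrix with $k=2m\kappa+1$. Let $S$ be its output, or $S=\emptyset$ if it outputs more than $\gamma k$ points.
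\item For each $v\in V$, take any center $(0,v,x)\in S$, if there is one. Guess $\chi(v_h)=A$ if it exists and $x$ begins with a syllable from $A$. Otherwise guess $B$.
\end{enumerate}
\end{algo}

By \eqref{eq:size} and the bound on $m$, Step 1 creates fewer than $n$ points, and $k<n$. Each matrix entry depends only on its two points and one value of one permutation. So the matrix is built in $\Oh(1)$ rounds by sorting. The random numbering is obtained by sorting random keys of $\Oh(\log n)$ bits, which are distinct w.h.p.

\begin{lem}[\bf Structure of the instance]\label{lem:structure}
For $v\in V$, let $P_v$ consist of all points $(j,v_j,x)$ with $0\le j\le h$. The sets $P_v$ partition the non-padding points, and different sets are at distance $D$. The third coordinate is an isometry from $P_v$ onto $X_{\chi(v_h)}$ with the metric $\min\{d_\Gamma,D\}$. Consequently the instance is a metric space and $\opt\le6$.
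\end{lem}

\begin{proof}
The sets $P_v$ form a partition because each $\pi_j$ is a permutation. Step 2 gives distance $D$ to points in different sets. Since $hD\le T$, Lemma~\ref{lem:pair}(ii) shows that the third coordinate is a bijection from $P_v$ to $X_{\chi(v_h)}$.

For points of $P_v$ whose first coordinates differ by at most $1$, Step 2 assigns the claimed distance. If the first coordinates differ by at least $2$, then $d_\Gamma(x,y)\ge|\ell(x)-\ell(y)|>D$, so the assigned value $D$ is again correct. Finally, $\kappa$ centers cover each $P_v$ within distance $6$ by Lemma~\ref{lem:pair}(i), and one center covers the padding.
\end{proof}

\begin{lem}[\bf Guarantee of \textsc{Compose}]\label{lem:guess}
For each $v\in V$, the guess for $\chi(v_h)$ is wrong with probability at most $\frac13+\frac1{10}$.
\end{lem}

\begin{proof}
Let $\psi$ be an isometry of the instance. The numberings $\iota$ and $\iota\circ\psi$ are equally likely and give the same matrix. Hence $S$ and $\psi^{-1}(S)$ have the same distribution, and $\Pr[p\in S]=\Pr[\psi(p)\in S]$ for every point $p$.

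Let $\cG=\chi(v_h)$. Exactly $m$ of the sets $P_u$ are copies of $X_\cG$, and exchanging two of them is an isometry. Therefore
\[
\mathbb E\,|S\cap P_v|\le\gamma k/m\le3\gamma\kappa .
\]
Acting by an element of $\cG$ on $P_v$, and fixing all other points, is also an isometry. By Lemma~\ref{lem:pair}(iii), the expected number of misleading centers in $P_v$ is thus $\mathbb E\,|S\cap P_v|/f\le1/10$.

Suppose that $\cA$ succeeds and $P_v$ has no misleading center. The cost of $S$ is at most $6\beta<D$. So the root $(0,v,1)$ has a center in $P_v$ at distance less than $D$. The third coordinate $x$ of this center has $\ell(x)<D$, so the center has the form $(0,v,x)$. Step 5 therefore finds a center. That center is not misleading, so it begins with a syllable from $\cG$, and the guess is correct.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compose}]
The error in Lemma~\ref{lem:guess} is bounded away from $1/2$. For each of the $\Oh(\log n)$ bits, run $\Oh(\log n)$ independent copies of \textsc{Compose} in parallel and take the majority. This finds $v_h$ for all $v$ w.h.p., in $\Oh(R)$ rounds and polynomial global space. All distances in the instances are integers of size at most $D\le6\beta+1$.
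\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:local}]
Keep $T$ and $f$ as above, and suppose that $6(t+\beta+1)\le T$. For $\cG\in\{A,B\}$, join two points of $X_\cG$ when their distance is at most $6$. Pad the graph to $n$ vertices with isolated vertices, and assign the identifiers by a uniformly random bijection.

The function $\ell$ changes by at most $6$ along an edge. So by Lemma~\ref{lem:pair}(ii), the two graphs have the same ball of radius $t+\beta+1$ around the root. Let $\mathcal E$ be the event that some selected vertex within $\beta$ hops of the root begins with a syllable from $A$. Then $\mathcal E$ has the same probability in both graphs.

An independent set has at most $\kappa$ vertices in $X_\cG$. By the symmetry argument of Lemma~\ref{lem:guess}, the probability that the algorithm succeeds and selects a misleading point is at most $\kappa/f\le1/30$. Hence $\Pr[\mathcal E]\ge\frac23-\frac1{30}$ for $\cG=A$, while $\Pr[\mathcal E]\le\frac13+\frac1{30}$ for $\cG=B$. This is a contradiction.
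\end{proof}

\section{Conclusion and Discussion}\label{sec:conc}

Under the 1-vs-2 cycles conjecture, a constant approximation for metric $k$-center takes $\Theta(\log\log\log n)$ low-local-space rounds. Neither a ratio as large as $(\log\log n)^{1-\eps}$ nor a factor $2^{\sqrt{\log n}}$ of extra centers changes this. Since low-dimensional Euclidean instances need only $\Oh(1)$ rounds \cite{CGGJ25}, general metrics are strictly harder. Our lower bound makes no claim about Euclidean inputs.

Two gaps remain. First, the best constant-round ratio is determined only up to a factor $\Oh(\log\log\log n)$. Improving the bound in Lemma~\ref{lem:word} from $T^{\Oh(T)}$ to $2^{\Oh(T)}$ would close this gap and give $\Theta(\log\log n)$. Second, we have not optimized the constant $25$, and we do not know the least ratio attainable in $\Oh(\log\log\log n)$ rounds.

\begin{thebibliography}{MKCWM15}
\small
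\bibitem[BBKO22]{BBKO22} A. Balliu, S. Brandt, F. Kuhn, D. Olivetti. Distributed $\Delta$-coloring plays hide-and-seek. STOC 2022.
\bibitem[BBO20]{BBO20} A. Balliu, S. Brandt, D. Olivetti. Distributed lower bounds for ruling sets. FOCS 2020.
\bibitem[BEFM21]{BEFM21} M. Bateni, H. Esfandiari, M. Fischer, V. Mirrokni. Extreme $k$-center clustering. AAAI 2021.
\bibitem[BFOSS26]{BFOSS26} S. Bhore, A. Filtser, E. Oh, H. Shin, H. Singh. Geometric hashing in MPC with applications to clustering and stochastic embeddings. arXiv:2610.21371.
\bibitem[BGKM16]{BGKM16} M. Brandenbursky, \'S. Gal, J. K\k{e}dra, M. Marcinkowski. The cancellation norm and the geometry of bi-invariant word metrics. \emph{Glasgow Math. J.} 58:153--176, 2016.
\bibitem[BLMU26]{BLMU26} M. Baumecker, R. Latypov, Y. Maus, J. Uitto. Near-optimal distributed 2-ruling sets on graphs with low arboricity. arXiv:2606.11974.
\bibitem[BS07]{BS07} S. Baswana, S. Sen. A simple and linear time randomized algorithm for computing sparse spanners in weighted graphs. \emph{Random Struct. Algorithms}, 2007.
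\bibitem[CCM23]{CCM23} S. Coy, A. Czumaj, G. Mishra. On parallel $k$-center clustering. SPAA 2023. arXiv:2304.05883.
\bibitem[CDP21]{CDP21} A. Czumaj, P. Davies, M. Parter. Component stability in low-space massively parallel computation. PODC 2021.
\bibitem[CGGJ25]{CGGJ25} A. Czumaj, G. Gao, M. Ghaffari, S. H.-C. Jiang. Fully scalable MPC algorithms for Euclidean $k$-center. ICALP 2025.
\bibitem[CJJLW26]{CJJLW26} A. Czumaj, S. H.-C. Jiang, Y. Jin, J. Lou, W. Wang. Fully scalable MPC algorithms for Euclidean clustering: constant approximation in constant rounds. arXiv:2604.00954.
\bibitem[CKP26]{CKP26} V. Cohen-Addad, F. Kuhn, Z. Parsaeian. An efficient massively parallel constant-factor approximation algorithm for the $k$-means problem. SODA 2026.
\bibitem[EIM11]{EIM11} A. Ene, S. Im, B. Moseley. Fast clustering using MapReduce. KDD 2011.
\bibitem[FPZ13]{FPZ13} A. Frid, S. Puzynina, L. Zamboni. On palindromic factorization of words. \emph{Adv. Appl. Math.}, 2013.
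\bibitem[Gha16]{Gha16} M. Ghaffari. An improved distributed algorithm for maximal independent set. SODA 2016.
\bibitem[GKU19]{GKU19} M. Ghaffari, F. Kuhn, J. Uitto. Conditional hardness results for massively parallel computation from distributed lower bounds. FOCS 2019.
\bibitem[Gon85]{Gon85} T. Gonzalez. Clustering to minimize the maximum intercluster distance. \emph{Theor. Comput. Sci.}, 1985.
\bibitem[GSZ11]{GSZ11} M. Goodrich, N. Sitchinava, Q. Zhang. Sorting, searching, and simulation in the MapReduce framework. ISAAC 2011.
\bibitem[GV07]{GV07} B. Gfeller, E. Vicari. A randomized distributed algorithm for the maximal independent set problem in growth-bounded graphs. PODC 2007.
\bibitem[HS85]{HS85} D. Hochbaum, D. Shmoys. A best possible heuristic for the $k$-center problem. \emph{Math. Oper. Res.}, 1985.
\bibitem[HZ23]{HZ23} A. Haqi, H. Zarrabi-Zadeh. Almost optimal massively parallel algorithms for $k$-center clustering and diversity maximization. SPAA 2023.
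\bibitem[KP12]{KP12} K. Kothapalli, S. Pemmaraju. Super-fast 3-ruling sets. FSTTCS 2012.
\bibitem[KPP20]{KPP20} K. Kothapalli, S. Pai, S. Pemmaraju. Sample-and-gather: fast ruling set algorithms in the low-memory MPC model. FSTTCS 2020.
\bibitem[KSV10]{KSV10} H. Karloff, S. Suri, S. Vassilvitskii. A model of computation for MapReduce. SODA 2010.
\bibitem[LW10]{LW10} C. Lenzen, R. Wattenhofer. Brief announcement: exponential speed-up of local algorithms using non-local communication. PODC 2010.
\bibitem[MKCWM15]{MKCWM15} G. Malkomes, M. Kusner, W. Chen, K. Weinberger, B. Moseley. Fast distributed $k$-center clustering with outliers on massive data. NIPS 2015.
\bibitem[RG20]{RG20} V. Rozho\v{n}, M. Ghaffari. Polylogarithmic-time deterministic network decomposition and distributed derandomization. STOC 2020.
\bibitem[Rol09]{Rol09} P. Rolli. Quasi-morphisms on free groups. arXiv:0911.4234.
\bibitem[RVW18]{RVW18} T. Roughgarden, S. Vassilvitskii, J. Wang. Shuffles and circuits (on lower bounds for modern parallel computation). \emph{J. ACM}, 2018.
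\bibitem[SEW13]{SEW13} J. Schneider, M. Elkin, R. Wattenhofer. Symmetry breaking depending on the chromatic number or the neighborhood growth. \emph{Theor. Comput. Sci.}, 2013.
\end{thebibliography}

\appendix
\section{Concentration inequalities}

\begin{lem}[\bf Chernoff bounds]\label{lem:chernoff}
Let $X$ be a sum of $q$ independent $\{0,1\}$-valued random variables. If $y\ge6\,\mathbb E X$, then $\Pr[X\ge y]\le2^{-y}$. Moreover, $\Pr[X\ge\mathbb EX+y]\le e^{-2y^2/q}$ for every $y>0$.
\end{lem}

\end{document}
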